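# Descent along varieties with nonzero Morava Euler characteristic, and the conjectures of Karpenko and of Kahn–Rost–Sujatha

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that mod $\ell$ motivic cohomology of weight less than $n$ satisfies descent along every smooth projective variety whose $K(n)$-Euler characteristic is nonzero mod $\ell$. We deduce Karpenko's conjecture that Chow groups of fixed codimension of large quadrics are torsion free. We also deduce the Kahn–Rost–Sujatha conjecture on unramified cohomology of quadrics, with its sharp bound, and an integral Lefschetz theorem for complete intersections of small degree.

## 1. Results

Let $q$ be a nondegenerate quadratic form over a field $F$ of characteristic $\ne2$. Let $Q\subset\mathbb P^N$ be its quadric and $h$ the hyperplane class. We write $H^{a,j}$ for motivic cohomology of degree $a$ and weight $j$, so that $H^{2j,j}(-,\mathbb Z)=\mathrm{CH}^j$.

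**Theorem A.** *If $\dim q>2^{b+1}$, then $H^{a,j}(\mathbb P^N,\mathbb Z)\to H^{a,j}(Q,\mathbb Z)$ is bijective for all $a$ and all $j\le b$. In particular $\mathrm{CH}^b(Q)=\mathbb Z\,h^b$ is torsion free.*

**Theorem B.** *Let $n\ge1$ and $\dim q>2^n$. For every $m$ invertible in $F$, the map*
$$H^n(F,\mu_m^{\otimes(n-1)})\to H^n_{\rm nr}(F(Q)/F,\mu_m^{\otimes(n-1)})$$
*is bijective. So is $W(F)/I^{n+1}(F)\to W_{\rm nr}/(W_{\rm nr}\cap I^{n+1}(F(Q)))$, where $W_{\rm nr}$ is the unramified Witt ring of $F(Q)/F$.*

The bound in Theorem B is sharp: the symbol of an anisotropic $n$-fold Pfister form dies over the function field of that form.

**Theorem C.** *Let $F$ have characteristic $0$. Let $X\subset\mathbb P^N_F$ be a smooth complete intersection of $r$ hypersurfaces of degrees between $2$ and $d$, with*
$$\dim X\ \ge\ 10\,r\,(2b+2)!\,d^{3b+3}.$$
*Then $H^{a,j}(\mathbb P^N,\mathbb Z)\to H^{a,j}(X,\mathbb Z)$ is bijective for all $a$ and all $j\le b$. In particular $\mathrm{CH}^b(X)=\mathbb Z\,h^b$. Moreover, $H^n_{\rm nr}(F(X)/F,\mu_m^{\otimes(n-1)})=H^n(F,\mu_m^{\otimes(n-1)})$ for $1\le n\le b+1$ and all $m$.*

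All three follow from a descent theorem. Let $\chi_n(V)$ be the $K(n)$-Euler characteristic of $V$ modulo $\ell$ (see §2). Let $\check C(Z)$ be the simplicial scheme with terms $Z^{k+1}$.

**Theorem D.** *Let $F$ be a field, $\ell\neq\operatorname{char}F$ a prime, and $V$ a smooth projective $F$-variety with $\chi_n(V)\ne0$. Let $Z$ be a smooth $F$-scheme to which $V$ maps Zariski locally, for example $Z=V$. Then for every smooth $U$, the map*
$$H^{a,j}(U,\mathbb Z/\ell)\to H^{a,j}(\check C(Z)\times U,\mathbb Z/\ell)$$
*is bijective for all $a$ and all $j<n$.*

### Previous results

Karpenko conjectured that for each $b$ the group $\mathrm{CH}^b(Q)$ is torsion free once $\dim q$ is large enough [K91, Conjecture 0.1]. He proved this for $b\le4$ [K90, K95], with the bounds $\dim q>8$ for $b=2$ and $\dim q>12$ for $b=3$. Sechin and Semenov [SS] proved torsion freeness for forms in $I^{n+2}$ and $b<2^n$, in characteristic $0$. For general forms, no case with $b\ge5$ was known. Theorem A proves the conjecture for all $b$. It does not prove the sharper bound $\dim q>4b$ that Karpenko has also proposed.

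The case $m=2$ of Theorem B is the Kahn–Rost–Sujatha conjecture; see [KRS] and, for a recent account, [LS]. It was known for $n\le4$ [KRS]. Orlov, Vishik and Voevodsky proved injectivity for all $n$ [OVV]. Surjectivity in higher degrees was known for special quadrics, such as Pfister quadrics with divisible coefficients [KS].

With rational coefficients, Theorem C follows from work of Paranjape [Pa] and Esnault–Levine–Viehweg [ELV] by decomposition of the diagonal. That method does not show that the torsion vanishes. I know of no earlier integral result in arbitrary codimension, even for cubic hypersurfaces over $\mathbb C$.

### Method

Petrov and Semenov [PS] bound the denominators of the Riemann–Roch transformation from $K(n)$ to Chow groups, and so pass information from $K(n)$ to cycles of small codimension. They also use the fact that, for $K(n)$, a variety with invertible Euler characteristic behaves as if it had a rational point.

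We combine these two ideas, running the transformation in the opposite direction. In weight $b$, its denominators are generated by products of $b$ coefficients of the logarithm. Such denominators cannot make $1$ divisible by $\ell$, even after $v_n$ is inverted, provided $n>b$.

The use of $\nu_n$-varieties to control Čech schemes is due to Voevodsky [V2]. Theorem D is modelled on Bousfield's theorem on $K(n)$-equivalences of spaces [Bo], and Lemma 5 on the Ravenel–Wilson solution of the Conner–Floyd conjecture [RW]. Lemma 2 uses a projective dimension argument of the kind found in [JW]. Related results on Eilenberg–Mac Lane spaces are discussed in [BH]. Section 6 uses Birch's singular locus [Bi] and an analogue of the nerve lemma.

## 2. Conventions and quoted results

Schemes are separated and of finite type over a field. We use homotopy invariance, Gysin sequences and continuity of motivic cohomology. We also use the following facts, for $m$ invertible in $F$.

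**(M1)** For smooth $X$, the group $H^{a,j}(X,\mathbb Z/m)$ vanishes if $j<0$ or $a>2j$. It is unchanged by removing a closed subset of codimension $>j$, and by passing to the perfect closure of $F$.

**(M2)** We have $\mathbb Z/m(j)\simeq\tau_{\le j}R\alpha_*\mu_m^{\otimes j}$, where $\alpha$ is the change of topology from the étale site [V2, V4]. In particular $H^{a,j}(X,\mathbb Z/m)=0$ for $a<0$.

Now let $F$ be perfect and $\ell\ne\operatorname{char}F$. Let $\mathrm{MGL}$ and $H$ be the algebraic cobordism and motivic cohomology spectra, localized at $\ell$, and put $\bar H=H/\ell$. Let $\mathbb L$ be the Lazard ring localized at $\ell$, graded by dimension. The effective covers $f_j$ and slices $s_j$ are exact and commute with colimits.

**(M3)** The zero slice of the sphere is $H\mathbb Z$ [Le]. The spectrum $\mathrm{MGL}$ is effective, $\mathrm{MGL}_{2*,*}(F)=\mathbb L$, and compatibly $s_i\mathrm{MGL}=\Sigma^{2i,i}H\otimes\mathbb L_i$ [Ho].

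**(M4)** Let $K=K(\mathbb Z/\ell(b),a)$ be a motivic Eilenberg–Mac Lane space with $a\ge2b$. Then the $\bar H$-module $\bar H\wedge K$ is a direct sum of modules $\Sigma^{2j+s,j}\bar H$ with $j\ge b$ and $s\ge0$. See [V3] and [HKØ, Theorem 3.2 and §5].

**(M5)** The reduced power $P^i$ vanishes on $H^{2j,j}$ of a motivic space if $i>j$; for $\ell=2$ we put $P^i=\mathrm{Sq}^{2i}$. For each $k$, there is a class on a product of copies of $B\mu_\ell$ on which the admissible Steenrod monomials of degree $k$ take values linearly independent over $H^{*,*}(F,\mathbb Z/\ell)$. See [V1, §9 and §11].

Let $R=\mathbb Z_{(\ell)}[v_1,v_2,\dots]$, with $v_i$ of dimension $\ell^i-1$. Define $\lambda_j\in R[1/\ell]$ by Hazewinkel's formula
$$\lambda_0=1,\qquad \ell\lambda_j=\sum_{i<j}\lambda_i\,v_{j-i}^{\ell^i}.$$
The formal group law with logarithm $\sum\lambda_jt^{\ell^j}$ is classified by a map $\mathbb L\to R$. Killing $\ell$ and all $v_i$ with $i\ne n$ gives a map $\chi_n:\mathbb L\to\mathbb F_\ell[v_n]$ and a law of height $n$.

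For $V$ smooth, projective and equidimensional, $\chi_n(V)$ is the image of $[V]\in\mathbb L$. Over an imperfect field we compute it over the perfect closure.

**Lemma 1.** *Let $V\subset\mathbb P^t$ be a smooth complete intersection of degrees $d_1,\dots,d_r$, where $t=\sum_i\ell^{\,n\operatorname{ord}_\ell d_i}$. Then $\chi_n(V)\ne0$.*

*Proof.* The cobordism class of $V$ in $\mathbb P^t$ is $\prod_i[d_i](h)$. For a law of height $n$, the series $[d_i](h)$ begins with a nonzero multiple of $h^{\ell^{n\operatorname{ord}_\ell d_i}}$. So the product specializes to a nonzero multiple of $h^t$, which is the class of a rational point. ∎

## 3. Denominators of the logarithm

Let $\Lambda_b\subset R[1/\ell]$ be the $R$-module spanned by the products $\lambda_{i_1}\cdots\lambda_{i_b}$. It contains $1$.

**Lemma 2.** $R\cap\ell\Lambda_b\subset(\ell,v_1,\dots,v_b)$.

*Proof.* In $R[x_0,x_1,\dots]$ put
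$$g_j=\ell x_j-\sum_{i<j}x_iv_{j-i}^{\ell^i}\qquad(j\ge1).$$

We first show that the $g_j$ form a regular sequence modulo $\ell$. The reductions of $g_1,\dots,g_m$ involve only $x_0,\dots,x_{m-1}$ and $v_1,\dots,v_m$. Take a common zero over $\overline{\mathbb F}_\ell$. Suppose its $x$-coordinates begin with exactly $i$ zeros and its $v$-coordinates with exactly $k$ zeros. If $i+k<m$, then $g_{i+k+1}=-x_iv_{k+1}^{\ell^i}\ne0$ at this point, which is impossible. So the zero set has codimension $m$. This holds for every $m$, and polynomial rings are Cohen–Macaulay, so the sequence is regular.

Let $C$ be the part of $x$-degree $b$ of the Koszul complex on the $g_j$. It is a complex of free $R$-modules of length at most $b$, and $C/\ell$ is exact in positive degrees. Hence $H_0(C)$ has no $\ell$-torsion. The surjection $H_0(C)\to\Lambda_b$ given by $x_j\mapsto\lambda_j$ becomes bijective after inverting $\ell$, so it is bijective. Therefore $\Lambda_b/\ell$ has projective dimension at most $b$ over $R/\ell$.

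The element $1\in\Lambda_b/\ell$ is nonzero, since the dimension zero part of $\Lambda_b$ is $\mathbb Z_{(\ell)}$. Multiplying $g_j$ by $x_0^{j-1}$ shows by induction that $v_jx_0^j\in(\ell,g_1,\dots,g_j)$. Thus $v_1,\dots,v_b$ kill $1\in\Lambda_b/\ell$.

Suppose that some $u\in R$ outside $(\ell,v_1,\dots,v_b)$ also kills $1$. The Koszul complex on $v_1,\dots,v_b,u$ over $R/\ell$ is a free resolution of the quotient by these elements. Its tensor product with $\Lambda_b/\ell$ has the nonzero class $1$ in homological degree $b+1$. This contradicts the bound on projective dimension. ∎

## 4. Proof of Theorem D

By (M1) we may assume that $F$ is perfect. We work in the stable motivic category $\mathrm{SH}(F)$.

### 4.1. Slices

By (M3), and because $H^{*,0}(F,\mathbb Z)=\mathbb Z$, the functor $C\mapsto\Sigma^{2j,j}H\otimes C$ embeds $D(\mathbb Z_{(\ell)})$ fully faithfully in $\mathrm{SH}(F)$. Let $\mathcal T_j$ be its image.

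Call a spectrum $E$ *slice-constant* if $s_jE\in\mathcal T_j$ for all $j$. This property is preserved by colimits, extensions, retracts and bigraded suspensions. Put
$$\Pi_{j,s}(E)=\pi_{2j+s,j}(s_jE),\qquad \Pi_j=\Pi_{j,0},\qquad \bar\Pi_{j,s}(E)=\Pi_{j,s}(\bar H\wedge E).$$
These functors are homological and commute with filtered colimits.

If $E$ is an $\mathrm{MGL}$-module, then $\Pi_*(E)$ is a graded $\mathbb L$-module, and $\Pi_*(\mathrm{MGL})=\mathbb L$. If $E$ is a sum of bigraded suspensions of $\bar H$, then $\Pi_{j,s}(E)$ has a basis indexed by the summands $\Sigma^{2j+s,j}\bar H$.

**Lemma 3.** *Let $E$ be effective. Each of the following properties passes from $H\wedge E$ to $\mathrm{MGL}\wedge E$: being slice-constant; being $b$-effective; having $\Pi_*=0$.*

*Proof.* The spectrum $f_{j+1}\mathrm{MGL}\wedge E$ is $(j+1)$-effective. So $s_j(\mathrm{MGL}\wedge E)$ has a finite filtration with quotients $\Sigma^{2i,i}s_{j-i}(H\wedge E)\otimes\mathbb L_i$, for $0\le i\le j$. An effective spectrum is $b$-effective exactly when its slices below $b$ vanish. ∎

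### 4.2. The universal class of weight $b$

Let $\sigma^\infty$ be the stabilization functor from motivic $S^1$-spectra to $\mathrm{SH}(F)$, and $\omega^\infty$ its right adjoint. Both are exact and preserve sums. Fix $b\ge0$ and put
$$Y=\sigma^\infty\omega^\infty\Sigma^{2b,b}H,$$
with counit $\varepsilon:Y\to\Sigma^{2b,b}H$. The spectrum $Y$ is effective.

Let $\Theta=(\mathbb P^\infty)^{\wedge b}$, with hyperplane classes $x_1,\dots,x_b$. By adjunction, the class $x_1\cdots x_b$ lifts canonically through $\varepsilon$ to a map $g:\Sigma^\infty\Theta\to Y$.

**Lemma 4.** *The spectrum $\bar H\wedge Y$ is slice-constant and $b$-effective. The map $g_*:\bar\Pi_{j,0}(\Theta)\to\bar\Pi_{j,0}(Y)$ is surjective for every $j$.*

*Proof.* Let $K_e=K(\mathbb Z/\ell(b),2b+e)$, with fundamental class $\iota_e$. These are the spaces of the $S^1$-spectrum $\omega^\infty\Sigma^{2b,b}\bar H$, so
$$Y/\ell=\operatorname{colim}_e\Sigma^{-e}\Sigma^\infty K_e.$$
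Since $\bar H\wedge Y$ is a retract of $\bar H\wedge Y/\ell$, the first assertion follows from (M4). For the second, it suffices to prove surjectivity onto
$$\bar\Pi_{j,0}(Y/\ell)=\operatorname{colim}_e\bar\Pi_{j,e}(K_e).$$

*Step 1: reduction to $K_0$.* We claim that $\bar\Pi_{*,s}(K_e)=0$ for $s<e$. For $e=0$ this is (M4). The space $K_{e+1}$ is the bar construction of $K_e$, so it has a filtration with quotients $\Sigma^kK_e^{\wedge k}$, $k\ge1$. By (M4) and induction, the $k$-th quotient has $\bar\Pi_{*,s}=0$ for $s<k(e+1)$.

This proves the claim. It also shows that $\bar\Pi_{j,e}(K_e)\to\bar\Pi_{j,e+1}(K_{e+1})$ is onto. So every element of the colimit comes from some $y\in\bar\Pi_{j,0}(K_0)$.

The group $H^{p,w}(F,\mathbb Z/\ell)$ vanishes for $p\ge2w$ unless $p=w=0$. Together with the claim and (M4), this identifies $\bar\Pi_{j,e}(K_e)$ with the reduced motivic homology group $\bar H_{2j+e,j}(K_e)$. We may therefore pair its elements with cohomology classes.

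*Step 2: correcting $y$.* Consider the admissible monomials $P^I=P^{i_1}\cdots P^{i_t}$ of weight $j-b$. Put $e(I)=i_1-(\ell-1)(i_2+\dots+i_t)$. If $e(I)>b$, then $P^I\iota_0=0$ by (M5).

The classes $P^I(x_1\cdots x_b)$ with $e(I)\le b$ are linearly independent in $\mathbb F_\ell[x_1,\dots,x_b]$. This is the classical computation of Serre and Cartan: the leading monomial has exactly $i_k-\ell i_{k+1}$ variables with exponent $\ell^k$, for each $k\ge1$.

Hence, after subtracting from $y$ a class coming from $\Theta$, we may assume that $\langle P^I\iota_0,y\rangle=0$ for all these $I$.

Put $k=2j-2b$. If an admissible monomial $\theta$ of degree $k$ contains a Bockstein, then $\langle\theta\iota_0,y\rangle$ has negative weight and vanishes. Let $y_e\in\bar\Pi_{j,e}(K_e)$ be the image of $y$. By stability of the operations,
$$\langle\theta\iota_e,y_e\rangle=0\quad\text{for all admissible }\theta\text{ of degree }k.\tag{1}$$
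It remains to show that $y_e=0$ for some $e$.

*Step 3: étale comparison.* By (M4), the groups $\bar\Pi_{j,e}(K_e)$ do not change when we pass to $\bar F$. So assume $F=\bar F$. Then $H^{*,*}(F,\mathbb Z/\ell)=\mathbb F_\ell[\tau]$, with $\tau$ of bidegree $(0,1)$, and the Steenrod operations are $\tau$-linear.

Take the class given by (M5) and suspend it by $\mathbb P^1$ sufficiently often. We obtain a bidegree $(a,b')$ with $a>k$, $a\ge2b$ and $b'\ge b$, with the following property. On $K'=K(\mathbb Z/\ell(b'),a)$, with fundamental class $\iota'$, the classes $\theta\iota'$ for $\theta$ admissible of degree $k$ are independent over $\mathbb F_\ell[\tau]$. Put $e=a-2b$.

By (M2), the maps
$$K(\mathbb Z/\ell,a)\xrightarrow{\ \tau^b\ }K_e\xrightarrow{\ \tau^{b'-b}\ }K'$$
are étale local equivalences, where the first space is a constant simplicial set. Also by (M2), motivic cohomology of degree $a+k$ and large weight $w$ equals étale cohomology. So both maps induce isomorphisms on $\bar H^{a+k,w}$.

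The first isomorphism shows that the dimension of $\bar H^{a+k,w}(K_e)$ is the number of admissible monomials of degree $k$, by the Serre–Cartan computation. The second shows that the classes $\theta\iota_e$, multiplied by suitable powers of $\tau$, are independent in this group. They therefore form a basis. By (1), $y_e$ pairs to zero with the whole group.

If $y_e$ were nonzero, (M4) would give a class $\gamma\in\bar H^{a+k,j}(K_e)$ with $\langle\gamma,y_e\rangle=1$. Then $\langle\tau^{w-j}\gamma,y_e\rangle=\tau^{w-j}\ne0$. Hence $y_e=0$. ∎

### 4.3. The bottom class survives localization

Put $M=\mathrm{MGL}\wedge Y/\ell$. By Lemmas 3 and 4, it is slice-constant and $b$-effective. Let $\kappa\in\Pi_b(M)$ be the image of the bottom cell $(\mathbb P^1)^{\wedge b}\subset\Theta$.

**Lemma 5.** *The group $\Pi_b(M)$ is generated by $\kappa$, and $\ell\kappa=0$. If $v\in\mathbb L$ is homogeneous and $\chi_n(v)\ne0$ for some $n>b$, then $v^k\kappa\ne0$ for all $k\ge0$.*

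*Proof.* Put $N=\Pi_*(\mathrm{MGL}\wedge Y)$ and $N_0=\Pi_*(\mathrm{MGL}\wedge\Theta)$. The module $N_0$ is free over $\mathbb L$. It has a basis dual to the monomials $t_1^{i_1}\cdots t_b^{i_b}$ with all exponents positive, where the $t_i$ are the cobordism hyperplane classes.

Let $E$ be the cofibre of $g$. Since $\bar\Pi_{*,-1}(\Theta)=0$, Lemma 4 gives $\Pi_*(H\wedge E/\ell)=0$. By Lemma 3, $\Pi_*(\mathrm{MGL}\wedge E/\ell)=0$. So $N_0/\ell\to\Pi_*(M)$ is onto. This map factors through the injection $N/\ell\to\Pi_*(M)$. Hence
$$\Pi_*(M)=N/\ell,\qquad N=g_*N_0+\ell N.\tag{2}$$
This proves the first assertion.

The spectrum $\mathrm{MGL}_{\mathbb Q}$ is an $H\mathbb Q$-algebra [CD, §14.2 and §16.1]. The unit $H\to\mathrm{MGL}_{\mathbb Q}$ is our Riemann–Roch transformation. It sends $x_i$ to $\log(t_i)$, the logarithm of the universal law. Indeed, the image of the first Chern class is additive in line bundles and has linear term $t_i$.

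Consider the composite
$$\mathrm{MGL}\wedge Y\xrightarrow{\ \varepsilon\ }\Sigma^{2b,b}\mathrm{MGL}\wedge H\longrightarrow\Sigma^{2b,b}\mathrm{MGL}_{\mathbb Q}.$$
It induces an $\mathbb L$-linear map $\varphi:N\to\mathbb L\otimes\mathbb Q$ that sends the bottom class to $1$. The class $x_1\cdots x_b$ maps to $\prod\log(t_i)$. So $\varphi(g_*N_0)$ is the module $\Lambda$ spanned by products of $b$ coefficients of $\log$.

The map $\varphi$ factors through a shift of $\Pi_*(\mathrm{MGL}\wedge H)$. By the Thom isomorphism, this is finitely generated over $\mathbb Z_{(\ell)}$ in each degree. By (2) we have $\varphi(N)=\Lambda+\ell\varphi(N)$, so Nakayama's lemma gives $\varphi(N)=\Lambda$.

If $v^k\kappa=0$, then (2) now gives $v^k\in\ell\Lambda$. The map $\mathbb L\otimes\mathbb Q\to R\otimes\mathbb Q$ sends $\Lambda$ into $\Lambda_b$. By Lemma 2, the image of $v^k$ in $R$ lies in $(\ell,v_1,\dots,v_b)$. Then $\chi_n(v)^k=0$, a contradiction. ∎

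### 4.4. End of the proof

Let $\mathcal X$ be the suspension spectrum of the cofibre of $(\check C(Z)\times U)_+\to U_+$, and put $v=[V]$. The projection $Z\times V\to V$ has local sections, so $V_+\wedge\mathcal X=0$. This has two consequences.

1. If $v$ acts invertibly on an $\mathrm{MGL}$-module $E$, then $[\mathcal X,E]=0$. Indeed, multiplication by $v$ on $\mathrm{MGL}$ factors through $\mathrm{MGL}\wedge V_+$, by means of the fundamental class of $V$. So $v$ acts as zero on $\mathrm{MGL}\wedge\mathcal X$.
2. If $E$ is an $H$-module, then a power of $\ell$ kills $[\mathcal X,E]$. This follows by transfer from a closed point of $V$.

We prove by induction on $b$, for $0\le b<n$, that $[\mathcal X,E]=0$ for all $E\in\mathcal T_b$. This implies Theorem D.

Let $J=M[v^{-1}]$, which is slice-constant. By Lemma 5, $\kappa$ has order $\ell$ in $\Pi_b(J)$. Since $\mathbb Q/\mathbb Z_{(\ell)}$ is injective, there is a homomorphism $\Pi_b(J)\to\mathbb Q/\mathbb Z_{(\ell)}$ sending $\kappa$ to $1/\ell$. As $s_bJ\in\mathcal T_b$, this homomorphism is induced by a map
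$$s_bJ\to G:=\Sigma^{2b,b}H\otimes\mathbb Q/\mathbb Z_{(\ell)}.$$

Because $M$ is $b$-effective, the map $M\to J$ lifts to $f_bJ$. We get two maps
$$M\to f_bJ\to s_bJ\to G,\qquad M\to\Sigma^{2b,b}\bar H\xrightarrow{1/\ell}G,$$
the second induced by $\varepsilon$ and $\mathrm{MGL}\to H$. Both factor through $s_bM\in\mathcal T_b$, so both are determined by their effect on $\Pi_b(M)$. Both send the generator $\kappa$ to $1/\ell$, so they agree. Consequently
$$Y/\ell\xrightarrow{\ \varepsilon\ }\Sigma^{2b,b}\bar H\to G\quad\text{factors through }f_bJ.\tag{3}$$

Let $D$ be any wedge of ordinary spheres $S^i$, $i\in\mathbb Z$. Since $\mathcal X$ is effective, consequence 1 gives
$$[\mathcal X,f_0J\wedge D]=[\mathcal X,J\wedge D]=0.$$
The cofibre of $f_bJ\to f_0J$ is a finite extension of objects of $\mathcal T_0,\dots,\mathcal T_{b-1}$. The induction hypothesis therefore gives $[\mathcal X,f_bJ\wedge D]=0$.

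Now $\mathcal X$ lies in the image of $\sigma^\infty$. So every map $\mathcal X\to\Sigma^{2b,b}\bar H\wedge D$ lifts through the counit to $Y/\ell\wedge D$. By (3), its image in $[\mathcal X,G\wedge D]$ is zero.

The cofibre sequence $\Sigma^{2b,b}\bar H\to G\xrightarrow{\ell}G$ then shows that $\ell$ acts injectively on $[\mathcal X,G\wedge D]$. By consequence 2, this group is zero. Since $D$ is arbitrary, the same sequence gives $[\mathcal X,\Sigma^{2b,b}\bar H\wedge D]=0$ for all $D$.

Finally, for $E\in\mathcal T_b$, every shift of $E/\ell$ has the form $\Sigma^{2b,b}\bar H\wedge D$. So $\ell$ acts bijectively on $[\mathcal X,E]$, and this group vanishes by consequence 2. ∎

## 5. Quadrics

Fix $b$ and a prime $\ell$ invertible in the base field. Coefficients are $\mathbb Z/\ell$ unless indicated.

For a morphism $T\to S$ of simplicial smooth schemes, let $H^{a,j}(S,T)$ be the cohomology of its cone. Call the morphism *$c$-connected* if these groups vanish for $a\le c$ and $j\le b$. Call it *acyclic* if it is $c$-connected for all $c$. For a scheme over a field, these words refer to the structure morphism. By (M2), every morphism is $(-1)$-connected.

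**Lemma 6.** *Let $S$ be smooth over a perfect field, and $T$ a simplicial smooth $S$-scheme. If $T_s\to\operatorname{Spec}k(s)$ is $c$-connected for every point $s\in S$, then $T\to S$ is $c$-connected.*

*Proof.* The relative groups have Gysin sequences in the base. They also commute with passage to generic points, since by (M2) each group involves only finitely many simplicial degrees. So there is a coniveau spectral sequence converging to $H^{a,j}(S,T)$. Its terms in total degree $a$ are sums of the groups $H^{a-2p,j-p}(\operatorname{Spec}k(s),T_s)$, for $s$ of codimension $p$. These vanish for $a\le c$ and $j\le b$. ∎

For smooth $X\subset\mathbb P^N$, let $X^\circ\subset\mathbb A^{N+1}\setminus0$ be the punctured affine cone.

**Lemma 7.** *If $N\ge b$ and $X^\circ$ is acyclic, then $X\to\mathbb P^N$ is acyclic.*

*Proof.* The Gysin sequences of the two $\mathbb G_m$-torsors give an exact sequence
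$$H^{a-2,j-1}(\mathbb P^N,X)\to H^{a,j}(\mathbb P^N,X)\to H^{a,j}(\mathbb A^{N+1}\setminus0,X^\circ).$$
For $j\le b$ the last group vanishes, by (M1) and the hypothesis. Induct on $j$. ∎

### Proof of Theorem A

Take $\ell=2$. We show by induction on $b$, for all fields of characteristic $\ne2$ at once, that $Q^\circ$ is acyclic if $\dim q>2^{b+1}$.

*Isotropic case.* Write $q=xy+q_1(z)$. The subset $\{x=0,\ z=0\}$ of $Q^\circ$ has codimension $\dim q-2>b$. So we may replace $Q^\circ$ by its complement $U$.

The function $x:U\to\mathbb A^1$ is smooth. Over $\mathbb G_m$ it is a trivial affine space bundle. Its fibre over $0$ is $\mathbb A^1\times Q_1^\circ$, where $Q_1$ is the quadric of $q_1$. The Gysin sequence gives
$$H^{a,j}(\mathbb A^1,U)\cong H^{a-2,j-1}(\operatorname{Spec}F,Q_1^\circ).$$
For $j\le0$ this vanishes by (M1). For $1\le j\le b$ it vanishes by induction, since $\dim q_1\ge2^{b+1}-1>2^b$.

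*General case.* We may assume $F$ perfect. Let $V$ be the quadric of a nondegenerate subform of dimension $2^{b+1}+1$. By Lemma 1, $\chi_{b+1}(V)\ne0$. By Theorem D, both horizontal maps in the square
$$\begin{array}{ccc}\check C(V)\times Q^\circ&\to&Q^\circ\\ \downarrow&&\downarrow\\ \check C(V)&\to&\operatorname{Spec}F\end{array}$$
are acyclic.

The form $q$ is isotropic over every residue field of $V^{k+1}$. By the isotropic case and Lemma 6, the left map is acyclic in each simplicial degree, and hence acyclic. So the right map is acyclic, which completes the induction.

By Lemma 7, multiplication by $2$ is bijective on $H^{a,j}(\mathbb P^N,Q;\mathbb Z)$ for $j\le b$. By transfer, these groups inject into the corresponding groups over a splitting field of $q$ of $2$-power degree. Over that field $Q$ is cellular, and $\mathrm{CH}^i(Q)=\mathbb Zh^i$ for $i\le b$ because $2b<\dim Q$. So the relative groups vanish there, and hence over $F$. ∎

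**Lemma 8.** *Let $X\subset\mathbb P^N$ be a smooth complete intersection of dimension at least $n+1$, where $n\ge1$. Let $m$ be invertible in $F$, and put $A=\mu_m^{\otimes(n-1)}$. Suppose that restriction from $\mathbb P^N$ to $X$ is bijective on $H^{*,n-1}(-,\mathbb Z/m)$. Then $H^n(F,A)\to H^n_{\rm nr}(F(X)/F,A)$ is bijective.*

*Proof.* By Bloch–Ogus theory, the unramified group is $H^0(X,R^n\alpha_*A)$. So (M2) gives a natural exact sequence
$$H^{n,n-1}(X,\mathbb Z/m)\to H^n_{\text{ét}}(X,A)\to H^n_{\rm nr}\to H^{n+1,n-1}(X,\mathbb Z/m)\to H^{n+1}_{\text{ét}}(X,A).$$
Compare it with the same sequence for $\mathbb P^N$, whose middle term is $H^n(F,A)$.

Restriction is bijective on the first and fourth terms by hypothesis. It is bijective on the second term and injective on the fifth, by the étale weak Lefschetz theorem and the Hochschild–Serre spectral sequence. Apply the five lemma. ∎

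### Proof of Theorem B

For $n=1$, the cohomological statement holds because $Q$ is geometrically simply connected. For $n\ge2$ we have $\dim Q\ge2^n-1\ge n+1$. Apply Theorem A with $b=n-1$, and then Lemma 8.

For the Witt ring, put $I^i_{\rm nr}=W_{\rm nr}\cap I^i(F(Q))$. The Milnor conjecture [OVV] and compatibility with residues give maps
$$H^i(F,\mathbb Z/2)\cong I^i(F)/I^{i+1}(F)\to I^i_{\rm nr}/I^{i+1}_{\rm nr}\hookrightarrow H^i_{\rm nr}(F(Q)/F,\mathbb Z/2).$$
The composite is bijective for $0\le i\le n$, so the middle map is bijective too. The statement follows from these bijections on graded pieces. ∎

## 6. Complete intersections

In this section fields have characteristic $0$. We fix $b$, $\ell$ and $d\ge2$. The bounds will not depend on $\ell$.

A *system* is a list $f=(f_i)$ of forms on a vector space $A$, with assigned degrees $1\le d_i\le d$. Let $\operatorname{Sing}(f)\subset A$ be the closed cone on which the gradients $\nabla f_i$ are linearly dependent. Let $\rho(f)$ be its codimension, with $\rho(f)=\dim A$ if it is empty. Put
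$$X(f)=\{f=0\}\setminus\operatorname{Sing}(f).$$
This is a smooth scheme.

**Lemma 9.** *If $f$ has at most $r$ forms and $\rho(f)>rd^{b+1}$, then $\check C(X(f))$ is acyclic.*

*Proof.* Put $t=\sum_i\ell^{(b+1)\operatorname{ord}_\ell d_i}$. Then $t\le rd^{b+1}<\rho(f)$. So a general $\mathbb P^t\subset\mathbb P(A)$ misses the projectivization of $\operatorname{Sing}(f)$. By Bertini's theorem it meets $\{f=0\}$ in a smooth complete intersection $V$. This variety lifts Zariski locally to $X(f)$. Apply Lemma 1 and Theorem D with $n=b+1$. ∎

Write
$$f_i(sx+ty)=\sum_es^{d_i-e}t^ef_{i,e}(x,y).$$
For $\mathbf x=(x_0,\dots,x_k)\in A^{k+1}$, let $f^{\mathbf x}$ be the system in the variable $y$ consisting of all $f_i(y)$ and all $f_{i,e}(x_p,y)$ with $0<e<d_i$ and $0\le p\le k$.

If $f$ has at most $r$ forms, then $f^{\mathbf x}$ has at most $(k+1)dr$ forms. When all $f(x_p)=0$, the equation $f^{\mathbf x}(y)=0$ says that $f$ vanishes on the span of $x_p$ and $y$, for each $p$.

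**Lemma 10.** *Let $f$ have at most $r$ forms. Then the set $T_k=\{(\mathbf x,y):y\in\operatorname{Sing}(f^{\mathbf x})\}$ has codimension at least $\rho(f)-(k+1)dr$ in $A^{k+2}$.*

*Proof.* Work over $\bar F$. Fix a nonzero vector of coefficients, and let $\Phi(\mathbf x,y)$ be the corresponding combination of the $y$-gradients of the forms in $f^{\mathbf x}$. The coefficients vary in a space of dimension at most $(k+1)dr$. So it suffices to show that $\{\Phi=0\}$ has codimension at least $\rho(f)$.

Group the terms of $\Phi$ by their multidegree in $(x_0,\dots,x_k,y)$. Each group has the form
$$\sum_{d_i=\delta}c_i\nabla f_i(y)\qquad\text{or}\qquad\sum_{d_i=\delta}c_i\nabla_yf_{i,e}(x_p,y),$$
with $\delta,e,p$ fixed. Choose positive weights on the variables that separate these multidegrees. Let $\Psi$ be the group of highest weight whose coefficients are not all zero.

The nonzero coordinates of $\Psi$ are leading forms of coordinates of $\Phi$. Hence $\dim\{\Phi=0\}\le\dim\{\Psi=0\}$.

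We have $\nabla_yf_{i,e}(z,z)=\binom{d_i-1}{e-1}\nabla f_i(z)$. So the cone $\{\Psi=0\}$ meets the diagonal $A\subset A^{k+2}$ inside $\operatorname{Sing}(f)$. Every component of this cone passes through the origin, and therefore has codimension at least $\rho(f)$. ∎

Define $\beta_{-1}(r)=0$. For $c\ge0$, define
$$\beta_c(r)=\beta_{c-1}(r')+5r'd^{b+1},\qquad\text{where } r'=(c+1)dr.$$
When this recursion is expanded, each term is at least twice the preceding one. Hence
$$\beta_c(r)\le10\,r\,(c+1)!\,d^{c+b+2}.\tag{4}$$

**Proposition 11.** *If $f$ has at most $r$ forms and $\rho(f)\ge\beta_c(r)$, then $X(f)$ is $c$-connected.*

*Proof.* We induct on $c$, for all fields and all $r$ at once. The case $c=-1$ is trivial. Let $c\ge0$, $X=X(f)$ and $r'=(c+1)dr$.

*Small sets.* Call a closed subset of a power of $A$ *small* if its codimension exceeds $2r'+b$. By (M1), removing a small set from a smooth subscheme of codimension at most $2r'$ does not change its cohomology in weights $\le b$.

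For $k\le c$, let $D_k\subset A^{k+1}$ be the closure of the set of $\mathbf x$ with
$$\rho(f^{\mathbf x})\le\beta_{c-1}(r')+r'd^{b+1}.$$
Lemma 10 and a count of fibre dimensions give
$$\operatorname{codim}D_k\ge4r'd^{b+1}-r'>2r'+b.$$
So $D_k$ is small. The sets $T_k$ and $\operatorname{Sing}(f)$ are small as well.

*A simplicial scheme of lines.* Let
$$W=\{(x,y):y\in X,\ x\in X(f^y)\}\subset X\times X.$$
The projection $y:W\to X$ is smooth by the Jacobian criterion. Let $B_\bullet$ be its Čech nerve. Thus $B_k$ consists of the $(x_0,\dots,x_k,y)$ with all $(x_p,y)\in W$. We have a commutative square
$$\begin{array}{ccc}B_\bullet&\xrightarrow{\ y\ }&X\\ {\scriptstyle\mathbf x}\downarrow&&\downarrow\\ \check C(X)&\to&\operatorname{Spec}F.\end{array}$$

The bottom map is acyclic by Lemma 9. The top map is acyclic over $X\setminus D_0$, by Lemmas 9 and 6. Each $B_k\to X$ is smooth, so the preimage of $D_0$ has codimension $>b$ in every $B_k$. Hence the top map is acyclic. For $j\le b$ we obtain
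$$H^{c,j}(\operatorname{Spec}F,X)\cong H^{c,j}(\check C(X),B_\bullet).\tag{5}$$

*The left map.* We claim that $B_k\to X^{k+1}$ is $(c-1)$-connected for $k\le c$. Put
$$B'_k=\{(\mathbf x,y):\mathbf x\in X^{k+1}\setminus D_k,\ y\in X(f^{\mathbf x})\}.$$
The map $B_k'\to X^{k+1}\setminus D_k$ is smooth. Its fibres are $(c-1)$-connected by induction, so it is $(c-1)$-connected by Lemma 6.

Both $B_k$ and $B_k'$ are smooth open subsets of the scheme defined by the equations $f(x_p)=0$ and $f^{\mathbf x}(y)=0$. There are at most $2r'$ such equations. The complements of both open subsets are small, since they lie in the union of $T_k$ and the preimages of $D_k$, $T_0$ and $\operatorname{Sing}(f)$ under coordinate projections. So both have the same cohomology as $B_k\cap B_k'$ in weights $\le b$. This proves the claim.

Now use the first quadrant spectral sequence
$$E_1^{k,t}=H^{t,j}(X^{k+1},B_k)\Rightarrow H^{k+t,j}(\check C(X),B_\bullet).$$
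By the claim, only $k=0$ contributes in total degree $c$. Together with (5), this shows that
$$H^{c,j}(\operatorname{Spec}F,X)\to H^{c,j}(X,W)\quad\text{is injective.}\tag{6}$$
This map is induced by the morphism of arrows $(W\xrightarrow{x}X)\to(X\to\operatorname{Spec}F)$ that is given by $y$ on the sources.

*The homotopy.* Consider the pairs $(x,y)\in A^2$ such that $(1-t)x+ty\in\operatorname{Sing}(f)$ for some $t$. Their closure has codimension at least $\rho(f)-1$, so it is small. Remove it from $W$, and call the result $W'$.

The formula $(1-t)x+ty$ defines a morphism $W'\times\mathbb A^1\to X$. By homotopy invariance, we may compute the map (6) using $x$ instead of $y$ on the sources. The morphism of arrows then factors through the identity arrow $X\to X$, whose relative cohomology vanishes.

So the injection (6) is zero. Hence $H^{c,j}(\operatorname{Spec}F,X)=0$ for $j\le b$. The groups in lower degrees vanish by induction, since $\rho(f)\ge\beta_{c-1}(r')$ and $r\le r'$. ∎

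### Proof of Theorem C

*Finite coefficients.* Let $f$ be the equations of $X$. Smoothness gives $\operatorname{Sing}(f)\cap\{f=0\}=\{0\}$. Hence $X(f)=X^\circ$ and $\dim\operatorname{Sing}(f)\le r$, so $\rho(f)>\dim X$.

By (4) and Proposition 11, $X^\circ$ is $(2b+1)$-connected. By (M1) it is then acyclic. Lemma 7 gives $H^{*,j}(\mathbb P^N,X;\mathbb Z/\ell)=0$ for $j\le b$ and every prime $\ell$.

*Rational coefficients.* We recall the known argument. Let $\Omega\supset F$ be a universal domain. By [ELV], $\mathrm{CH}_i(X_\Omega)\otimes\mathbb Q=\mathbb Q$ for $i\le b$ as soon as
$$N\ge b+\sum_k\binom{b+d_k}{b+1},$$
where the $d_k$ are the degrees of the equations. This holds here, since each binomial coefficient is at most $d^{b+1}$.

The generalized Bloch–Srinivas argument [Pa] then gives, over $\Omega$ and with rational coefficients,
$$\Delta_X=\sum_{i\le b}w_i\times h^{\dim X-i}+\Gamma.$$
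Here $w_i$ has codimension $i$, and $\Gamma$ is supported on $S\times X$ for a closed subset $S$ of codimension $>b$.

In weights $\le b$, the action of $\Gamma$ factors through negative weight cohomology of a resolution of $S$, so it is zero. Applying the decomposition to $h^i$ gives $w_i=h^i/\deg X$. So every class $u$ of weight $\le b$ satisfies
$$u=\frac1{\deg X}\sum_{i\le b}\pi_*(u\,h^{\dim X-i})\,h^i,$$
where $\pi$ is the structure morphism.

This identity also holds over $F$, because base change is injective on rational motivic cohomology. The same push-forwards recover the coefficients of a polynomial in $h$. Thus restriction from $\mathbb P^N$ is rationally bijective in weights $\le b$.

The relative groups vanish with coefficients $\mathbb Q$ and with coefficients $\mathbb Z/\ell$ for all $\ell$. So they vanish with coefficients $\mathbb Z$. The statement on unramified cohomology follows from Lemma 8. ∎
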